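\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{hyperref}
\usepackage[margin=1.90cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\diver}{\operatorname{div}}

\title[The geometry forced by the Calder\'on-Zygmund inequality]{The geometry forced by the Calder\'on-Zygmund inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a complete Riemannian manifold, the usual definitions of second order Sobolev space agree exactly when the $L^p$-Calder\'on-Zygmund inequality holds. Many curvature conditions are known to imply this inequality. We go in the opposite direction, and recover from it a structure theory of Cheeger-Colding-Naber type with no assumption on the curvature. If a sequence of manifolds satisfies uniform doubling, Poincar\'e and $L^p$-Calder\'on-Zygmund inequalities for some $p\ge2$, then its Gromov-Hausdorff limits, collapsed or not, are rectifiable and have constant dimension. If $p$ exceeds the doubling exponent, the Poincar\'e inequality follows from the other two conditions, and the limits are Riemannian manifolds outside a closed null set. As an application, the Sobolev spaces can differ for all the metrics of a quasi-isometry class.
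\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a smooth, connected, complete Riemannian manifold without boundary, with $n\ge2$, and let $1<p<\infty$. Three second order Sobolev spaces are in common use on $M$.

\begin{definition}
The space $W^{2,p}(M)$ consists of the functions $u$ such that $u$, $\nabla u$ and $\Hess u$ are in $L^p$, and $W^{2,p}_0(M)$ is the closure of $C^\infty_c(M)$ in it. The space $H^{2,p}(M)$ consists of the functions $u$ such that $u$ and $\Delta u$ are in $L^p$.
\end{definition}

One has $W_0^{2,p}(M)\subseteq W^{2,p}(M)\subseteq H^{2,p}(M)$. Answering a question of E. Hebey, G. Veronelli \cite{V} proved that the first inclusion can be strict for $p\ge2$, and he showed that the second one can be strict as well. By \cite[Remark 2.1]{V} and the closed graph theorem, the three spaces coincide if and only if $M$ supports the Calder\'on-Zygmund inequality
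\begin{equation}\label{CZ}\tag{$\mathrm{CZ}_p$}
\|\Hess u\|_p\le C_Z\big(\|\Delta u\|_p+\|u\|_p\big),\qquad u\in C^\infty_c(M).
\end{equation}

Sufficient conditions for \eqref{CZ} have been studied at length since the work of B. G\"uneysu and S. Pigola \cite{GP}. A lower Ricci bound is enough for $p\le2$, \cite{GP,CCT}. For all $p$ it is enough to have a lower Ricci bound and positive injectivity radius, \cite{MMPV}, or bounded sectional curvature, \cite{HW}. Counterexamples can be found in \cite{GP,DN,HMRV}. Much less is known about necessary conditions.

\begin{problem}\label{Pb}
Suppose that the three Sobolev spaces coincide. What does this say about the geometry of $M$?
\end{problem}

Since \eqref{CZ} holds on every closed manifold with some constant, an answer has to be uniform in $C_Z$. It is thus naturally expressed in terms of Gromov-Hausdorff limits. For a single non-compact $M$, these include the limits of $(M,g,o_i)$ with $o_i\to\infty$.

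We write $V(x,r)$ for the measure of the ball $B_r(x)$, and $f_B=\fint_Bf$ for the mean value of $f$ on $B$. We consider the two standard hypotheses of first order analysis:
\begin{gather}
V(x,R)\le C_D(R/r)^\nu\,V(x,r),\qquad x\in M,\quad 0<r\le R\le1,\label{D}\tag{$\mathrm D_\nu$}\\
\fint_{B_r(x)}|f-f_{B_r(x)}|^2\le C_P\,r^2\fint_{B_r(x)}|\nabla f|^2,\qquad x\in M,\quad 0<r\le1,\quad f\in\mathrm{Lip}_{\rm loc}(M).\label{P}\tag{P}
\end{gather}
Necessarily $\nu\ge n$. This pair of conditions is invariant under quasi-isometries, that is, under bi-Lipschitz changes of the metric. It allows limits as far from Euclidean as the sub-Riemannian Heisenberg group.

By a \emph{limit} of $(M_i,g_i,o_i)$ we mean a pointed measured Gromov-Hausdorff limit $(X,d,\mu,o)$, where the Riemannian measures are normalized by $V(o_i,1)=1$. If \eqref{D} holds uniformly, limits exist along subsequences.

\begin{definition}
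A Borel set $A\subseteq X$ is an $m$-piece if there is a bi-Lipschitz embedding $u:A\to\R^m$ such that $u_\#(\mu|_A)$ is absolutely continuous. The space $X$ is $m$-rectifiable if it is a countable union of $m$-pieces, up to a $\mu$-null set.
\end{definition}

Under a uniform lower Ricci bound, J. Cheeger and T. H. Colding \cite{CC} proved that limits are covered almost everywhere by pieces. T. H. Colding and A. Naber \cite{CN} proved that the pieces have the same dimension. These theorems were extended to $\mathrm{RCD}$ spaces in \cite{MN,BS}, and to Kato and Dynkin bounds on the Ricci curvature by G. Carron, I. Mondello and D. Tewodrose \cite{CMT1,CMT2}. Our main result shows that the curvature hypothesis can be replaced by the equality of the Sobolev spaces.

\begin{theorem}\label{th_main}
Let $2\le p<\infty$. Let $X$ be a limit of complete $n$-dimensional manifolds which satisfy \eqref{D}, \eqref{P} and \eqref{CZ} with the same constants. Then there is a single integer $m\le n$ such that $X$ is $m$-rectifiable.
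\end{theorem}

A lower Ricci bound implies the three hypotheses with $p=2$, by the Bishop-Gromov, Buser and Bochner inequalities. The hypotheses, however, give no control on the curvature. For instance, they hold uniformly for any $C^1$-bounded, uniformly positive family of metrics on a torus. The Heisenberg group shows that \eqref{CZ} cannot be dropped; see Section \ref{sec_ex}. For large $p$ one can drop \eqref{P}, and the conclusion is stronger than the one which holds under a lower Ricci bound.

\begin{theorem}\label{th_large}
Let $\nu<p<\infty$.
\begin{itemize}
\item[(a)] On a complete manifold, \eqref{D} and \eqref{CZ} imply \eqref{P}, with $C_P=C_P(n,p,\nu,C_D,C_Z)$. Hence they imply the parabolic Harnack inequality and two-sided Gaussian heat kernel bounds, at scales at most $1$.
\item[(b)] Let $X$ be a limit of complete $n$-dimensional manifolds which satisfy \eqref{D} and \eqref{CZ} with the same constants. Then, for a single $m\le n$, an open subset of $X$ of full measure is locally isometric to open sets of $\R^m$ endowed with Riemannian metrics of class $C^{0,1-\nu/p}$.
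\end{itemize}
\end{theorem}

Part (a) should be compared with \cite{BCF}, where \eqref{P} is derived from an $L^p$ gradient estimate together with an $L^p$ Poincar\'e inequality. Here no Poincar\'e inequality, Sobolev inequality or heat kernel bound is assumed. By part (b), the constant $C_Z$ must blow up along any uniformly doubling sequence whose limit has a dense set of points with a non-Euclidean tangent cone. For sharp singular points under lower curvature bounds, this phenomenon was discovered by G. De Philippis and J. N\'u\~nez-Zimbr\'on \cite{DN}.

In the non-collapsed case we also answer Problem \ref{Pb} on the manifold itself.

\begin{theorem}\label{th_UR}
Let $2\le p<\infty$. Suppose that $M$ satisfies \eqref{P}, \eqref{CZ} and $C_V^{-1}r^n\le\vol B_r(x)\le C_Vr^n$ for all $x\in M$ and $r\le1$. Then every ball of radius $R\le1$ contains a compact set of volume at least $cR^n$ which has a $C$-bi-Lipschitz embedding in $\R^n$. The constants $c,C>0$ depend only on $n,p,C_V,C_P,C_Z$. If $p>n$, then \eqref{P} is superfluous and the set can be taken to be a closed ball.
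\end{theorem}

So, in the presence of \eqref{P}, the $L^2$-boundedness of the second order Riesz transform $\Hess(1-\Delta)^{-1}$ implies uniform rectifiability in the sense of \cite{BHS}, at scales at most $1$. Under lower Ricci bounds, uniform rectifiability is due to M. Hyde, M. Villa and I. Y. Violo \cite{HVV}.

One may hope to repair examples such as those in \cite{V} by passing to a better quasi-isometric metric. This is not always possible.

\begin{corollary}\label{cor}
For every $n\ge3$ there is a complete metric $g_0$ on $\R^n$, satisfying \eqref{D} and \eqref{P}, such that $W^{2,p}(\R^n,g)\subsetneq H^{2,p}(\R^n,g)$ for every smooth metric $g$ quasi-isometric to $g_0$ and every $p\in[2,\infty)$.
\end{corollary}

Let us describe the proof of Theorem \ref{th_main}. Volume monotonicity, Laplacian comparison, the segment inequality and Lipschitz bounds for harmonic functions are not available. We use instead two properties of the heat kernel $k_t$ of $\R^n$. If $u$ is affine, then
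\[
\langle\nabla u,\nabla_xk_t\rangle+\langle\nabla u,\nabla_yk_t\rangle=0,\qquad
2t\langle\nabla u,\nabla_yk_t\rangle+(u(y)-u(x))k_t=0.
\]
On a manifold both identities hold for general $u$, with an error which is essentially $\Hess u$ paired with two gradients of the heat kernel. The inequality \eqref{CZ} puts the Hessian in $L^2$ and the gradients in $L^4$, which is just enough to estimate the error. The second identity shows that a map to $\R^m$ with almost parallel, almost orthonormal gradients either is bi-Lipschitz on a large set, or can be given one more component. The first identity shows that $\log k_t(x,x)$ has weak derivatives which stay bounded as $t\to0$. Since this function grows like $\frac m2\log\frac1t$ on an $m$-piece, $m$ is constant.

Some ingredients are borrowed. The interpolation formula for the commutator with the heat semigroup is that of L. Ambrosio and D. Trevisan \cite{AT}. The use of maximal functions to propagate splitting maps comes from \cite{CC}; see also \cite{BPS}. The idea that Sobolev vector fields preserve the dimension is that of E. Bru\`e and D. Semola \cite{BS}, although we use no flows.

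We do not treat $p<2$, and we do not know the optimal exponent in Theorem \ref{th_large}; see Remark \ref{rmk}. For $p\le\nu$ our charts, unlike those of \cite{CC}, are not shown to be almost isometric.

Theorems \ref{th_main}, \ref{th_large} and \ref{th_UR} are proved in the next three sections. The final section contains the example of Corollary \ref{cor}.

\section{Proof of Theorem \ref{th_main}}

Integrals on $M$ are taken with respect to a constant multiple $\mu$ of the Riemannian measure. The letters $c,C$ denote positive \emph{structural} constants, which depend only on $n,p,\nu$ and the constants in the hypotheses. Let $P_t=e^{t\Delta}$, with kernel $k_t$. We begin with three facts which do not use \eqref{P}.

First, since $M$ is a length space, a covering argument (see \cite[Section 5.2]{SC}) gives, for $r\le1$ and $R\ge r$,
\begin{equation}\label{vol}
V(x,R+r)\le CV(x,R),\qquad V(x,R)\le e^{CR/r}V(x,r),\qquad V(y,r)\le Ce^{Cd(x,y)/r}V(x,r).
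\end{equation}
In particular $M$ is stochastically complete.

Second, let $R\le1$ and $\psi\ge0$, and suppose that $\fint_{B_s(x)}\psi\le a$ for all $s\ge R$. Then
\begin{equation}\label{max}
\mu\Big\{y\in\overline B_R(x):\ \sup_{s>0}\fint_{B_s(y)}\psi>\lambda a\Big\}\le\frac C\lambda V(x,R),\qquad\lambda>0.
\end{equation}
Indeed the averages with $s\ge R$ are at most $Ca$ by \eqref{vol}, and those with $s<R$ are handled by the Vitali covering lemma.

Third, as $p\ge2$, an integration by parts gives $\|\nabla u\|_p^2\le C\|u\|_p\|\Hess u\|_p$ on $C_c^\infty(M)$. The space $C_c^\infty(M)$ is dense in $H^{2,p}(M)$, \cite[Appendix A]{GP2}, and $\|\Delta P_t\|_{p\to p}\le C(p)/t$, \cite{Stein}. Hence \eqref{CZ} implies
\begin{equation}\label{semi}
\|P_tf\|_p+t^{1/2}\|\nabla P_tf\|_p+t\|\Hess P_tf\|_p+t^{3/2}\|\nabla\Delta P_tf\|_p\le C\|f\|_p,\qquad0<t\le1.
\end{equation}

We write $\Phi_t(x,y)$ for any function $CV(x,\sqrt t)^{-1}e^{-cd^2(x,y)/t}$, where $c$ and $C$ may change at each occurrence. With this convention, \eqref{vol} gives, for $0<t\le\tau\le1$,
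\begin{equation}\label{conv}
\Phi_t(x,y)\le\Phi_t(y,x),\qquad\int\Phi_t(x,\cdot)\le C,\qquad\int\Phi_\tau(x_0,x)\Phi_t(x,y)\,d\mu(x)\le\Phi_\tau(x_0,y).
\end{equation}
By the theorem of Grigor'yan and Saloff-Coste, doubling and \eqref{P} at scales at most $1$ are together equivalent to two-sided Gaussian bounds for $t\le1$, and also to the parabolic Harnack inequality at these scales; see \cite[Chapter 5]{SC} and \cite[Section 2]{HS}. Thus $k_t$ has structural H\"older bounds, and for $t\le1$
\begin{equation}\label{gauss}
k_t+t|\partial_tk_t|\le\Phi_t,\qquad k_t(x,y)\ge cV(x,\sqrt t)^{-1}e^{-Cd^2(x,y)/t}.
\end{equation}
Applying \eqref{semi} to $k_t(x,\cdot)=P_{t/2}k_{t/2}(x,\cdot)$, we get
\begin{equation}\label{hessk}
t\|\Hess k_t(x,\cdot)\|_p+t^{3/2}\|\nabla\Delta k_t(x,\cdot)\|_p\le CV(x,\sqrt t)^{\frac1p-1}.
\end{equation}

\subsection{Estimates for the heat kernel}
The following lemma replaces the pointwise gradient estimate.

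\begin{lemma}\label{lem_grad}
There is a measurable function $(t,z)\mapsto\gamma_t(z)\in[1,\infty]$ such that, for $0<t\le\tau\le1$ and $x,z\in M$,
\[
|\nabla_zk_t(z,x)|\le\frac{\gamma_t(z)}{\sqrt t}\,\Phi_t(z,x),\qquad\int\gamma_t^4\,\Phi_\tau(x,\cdot)\le C.
\]
\end{lemma}

\begin{proof}
Let $a=k_t(x,\cdot)$ and $V=V(x,\sqrt t)$. For a compactly supported Lipschitz function $\varphi\ge0$, Young's inequality applied to the identity $\int|\nabla a|^4\varphi^4=-\int a\diver(\varphi^4|\nabla a|^2\nabla a)$ gives
\[
\int|\nabla a|^4\varphi^4\le C\int a^2|\Hess a|^2\varphi^4+C\int a^4|\nabla\varphi|^4.
\]
Take $\varphi=\chi e^{\epsilon d^2(x,\cdot)/t}$, where $\chi$ is a $1$-Lipschitz cut-off and $\epsilon>0$ is small and structural. Then $a^2\varphi^4\le V^{-1}\Phi_t(x,\cdot)$ and $a^4|\nabla\varphi|^4\le t^{-2}V^{-3}\Phi_t(x,\cdot)$. By H\"older's inequality and \eqref{hessk}, $\int|\Hess a|^2\Phi_t(x,\cdot)\le Ct^{-2}V^{-2}$. Letting $\chi\uparrow1$, we obtain
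\begin{equation}\label{L4}
\int|\nabla_zk_t(z,x)|^4e^{4\epsilon d^2(z,x)/t}\,d\mu(z)\le Ct^{-2}V(x,\sqrt t)^{-3}.
\end{equation}
We now integrate in the other variable, and define
\[
\gamma_{2t}(z)^4=1+t^2V(z,\sqrt t)^3\int|\nabla_zk_t(z,x)|^4e^{2\epsilon d^2(z,x)/t}\,d\mu(x).
\]
The semigroup law and H\"older's inequality give the first assertion:
\[
|\nabla_zk_{2t}(z,y)|\le\frac{\gamma_{2t}(z)}{\sqrt t\,V(z,\sqrt t)^{3/4}}\Big(\int k_t(x,y)^{4/3}e^{-2\epsilon d^2(z,x)/3t}\,d\mu(x)\Big)^{3/4}\le\frac{\gamma_{2t}(z)}{\sqrt t}\,\Phi_t(z,y).
\]
For $B=B_{\sqrt t}(x_0)$, Fubini's theorem, \eqref{vol} and \eqref{L4} give
\[
\int_B\gamma_{2t}^4\le\mu(B)+C\int e^{-cd^2(x_0,x)/t}\,d\mu(x)\le C\mu(B).
\]
The second assertion follows by covering $M$ with such balls, with bounded overlap.
\end{proof}

Let $\mathcal T$ be the linear span of the functions $k_\tau(x,\cdot)$, with $x\in M$ and $0<\tau\le1$. For $u\in\mathcal T$ put
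\[
h_r[u]=|\Hess u|+r|\nabla\Delta u|,\qquad
Z_t[u](x,y)=2t\langle\nabla u(y),\nabla_yk_t(x,y)\rangle+(u(y)-u(x))\,k_t(x,y).
\]
We also put $\ell_t(x)=\log k_t(x,x)$.

\begin{lemma}\label{lem_comm}
For $u\in\mathcal T$, $x_0\in M$, $0<t\le1$ and $h=h_{\sqrt t}[u]$, we have
\begin{align}
\iint|Z_t[u](x,y)|\,\Phi_t(x_0,x)\,d\mu(y)\,d\mu(x)&\le Ct\Big(\int h^2\,\Phi_t(x_0,\cdot)\Big)^{1/2},\label{estZ}\\
\int|\langle\nabla u,\nabla\ell_t\rangle|\,\Phi_1(x_0,\cdot)&\le C\Big(\int h^2\,\Phi_1(x_0,\cdot)\Big)^{1/2}.\label{estl}
\end{align}
\end{lemma}

\begin{proof}
Fix $x,y$. For $0<s<t$ let $a=k_s(x,\cdot)$ and $b=k_{t-s}(y,\cdot)$. Write $Yf=\langle\nabla u,\nabla f\rangle$, and set
\[
I(s)=\int b\,Ya,\qquad J(s)=\int uab.
\]
The values at the endpoints are
\[
I(t)=Y_yk_t(x,y),\qquad I(0)=-Y_xk_t(x,y)-\Delta u(x)k_t(x,y),\qquad J(t)-J(0)=(u(y)-u(x))k_t(x,y).
\]
We integrate by parts, and use $\langle\nabla a,\nabla Yb\rangle+\langle\nabla b,\nabla Ya\rangle=2\Hess u(\nabla a,\nabla b)+Y\langle\nabla a,\nabla b\rangle$. This gives
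\begin{align*}
I'&=-\int\big(\Delta a\,Yb+\Delta b\,Ya+b\,\Delta a\,\Delta u\big)=\int\big(2\Hess u(\nabla a,\nabla b)+b\langle\nabla\Delta u,\nabla a\rangle\big),\\
J'&=-2I-\int ab\,\Delta u.
\end{align*}
To justify these formulas, insert a $1$-Lipschitz cut-off equal to $1$ on $B_R(x)$. For large $R$, \eqref{gauss} and Lemma \ref{lem_grad} bound the additional terms by a constant, depending on $x$ and $y$, times
\[
\int_{M\setminus B_R(x)}(|u|+|\nabla u|+|\Delta u|)\,\gamma_s\gamma_{t-s}\,\Phi_1(x,\cdot).
\]
This tends to $0$ as $R\to\infty$, uniformly in $s$, because $u,\nabla u,\Delta u\in L^p$. Integrating in $s$, we find
\begin{gather*}
Y_xk_t+Y_yk_t+\Delta u(x)k_t=\int_0^tI'(s)\,ds,\qquad
Z_t[u]=2\int_0^tsI'(s)\,ds-\int_0^t\!\!\int ab\,\Delta u\,d\mu\,ds.
\end{gather*}
By Lemma \ref{lem_grad}, the absolute values of these two expressions are at most $Q(x,y)$ and $tQ(x,y)$ respectively, where
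\[
Q(x,y)=\int_0^t\!\!\int h(z)\,\frac{\gamma_s(z)\gamma_{t-s}(z)}{\sqrt{s(t-s)}}\,\Phi_s(x,z)\,\Phi_{t-s}(y,z)\,d\mu(z)\,ds.
\]
Let $\Gamma_t=\int_0^t\gamma_s\gamma_{t-s}(s(t-s))^{-1/2}ds$. Lemma \ref{lem_grad} and Minkowski's inequality give
\begin{equation}\label{Gamma}
\int\Gamma_t^2\,\Phi_\tau(x_0,\cdot)\le C,\qquad t\le\tau\le1.
\end{equation}
By \eqref{conv}, the left-hand side of \eqref{estZ} is at most $t\int h\,\Gamma_t\,\Phi_t(x_0,\cdot)$. So \eqref{estZ} follows from \eqref{Gamma}.

For \eqref{estl}, take $y=x$. The first identity gives $|Y\ell_t+\Delta u|(x)\le Q(x,x)/k_t(x,x)$. Of the two Gaussians in $Q(x,x)$, the one with the larger time is at most $C/V(x,\sqrt t)\le Ck_t(x,x)$. We integrate the other one against $\Phi_1(x_0,x)$, using \eqref{conv}. Since $|\Delta u|\le Ch$ and $\Gamma_t\ge1$, the left-hand side of \eqref{estl} is at most $\int h\,\Gamma_t\,\Phi_1(x_0,\cdot)$. We conclude by \eqref{Gamma}.
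\end{proof}

\subsection{Adding one coordinate}
For $u=(u_1,\dots,u_m)\in\mathcal T^m$, let $h_r[u]=\sum_jh_r[u_j]$, and let $G=(\langle\nabla u_j,\nabla u_l\rangle)_{j,l}$ be the Gram matrix.

\begin{definition}
Let $0<\rho\le1$. A point $z\in M$ is $(m,\rho)$-regular if there is $u\in\mathcal T^m$ such that
\[
G(z)=\mathrm{Id}\qquad\text{and}\qquad\fint_{B_s(z)}h_\rho[u]^p\le\rho^{-p}\quad\text{for all }s>0.
\]
\end{definition}

The condition becomes weaker as $\rho$ decreases. Every point is $(0,\rho)$-regular, and no point is $(n+1,\rho)$-regular.

\begin{proposition}\label{prop}
There are structural constants $L\ge3$ and $0<\kappa\le1/20$ with the following property. Let $z$ be $(m,\rho)$-regular, with map $u$, and let $\sigma=\kappa\rho$. Then there is a compact set $E\subseteq\overline B_\sigma(z)$, with $\mu(E)\ge\frac34V(z,\sigma)$, such that:
\begin{itemize}
\item[(i)] on $E$ the map $u$ is $C$-Lipschitz and $|G-\mathrm{Id}|\le1/4$;
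\item[(ii)] if $m\ge1$, then $\mu(E\cap u^{-1}(N))\le C\sigma^{-1}V(z,\sigma)|N|^{1/m}$ for every Borel set $N\subseteq\R^m$;
\item[(iii)] if $x\ne y$ are in $E$ and $|u(x)-u(y)|\le d(x,y)/L$, then $B_{2d(x,y)}(x)$ contains an $(m+1,\kappa d(x,y))$-regular point;
\item[(iv)] if $p>\nu$, then $E=\overline B_\sigma(z)$ and $|G(x)-G(y)|\le C(d(x,y)/\sigma)^{1-\nu/p}$ on $E$.
\end{itemize}
\end{proposition}

\begin{proof}
The constants $c,C,K,L$ below do not depend on $\kappa$, which is chosen last. Let $\theta=\nu/p$ if $p>\nu$, and $\theta=0$ otherwise. Put $H(x,s)=(\fint_{B_s(x)}h_\rho[u]^p)^{1/p}$ and
\[
E=\Big\{x\in\overline B_\sigma(z):\ H(x,s)\le\frac K\rho\max\{1,(\sigma/s)^\theta\}\ \text{ for all }s>0\Big\}.
\]
This set is compact. By \eqref{max} we can fix $K\ge1$ so that $\mu(E)\ge\frac34V(z,\sigma)$. If $p>\nu$, then \eqref{D} and \eqref{vol} show that $E=\overline B_\sigma(z)$ for $K$ large. Note that $z\in E$.

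Let $\xi\in\R^m$ be a unit vector and $w=|\nabla(\xi\cdot u)|$. Then $|\nabla w|\le h_\rho[u]$ and $w(z)=1$. For $x\in E$ and $s\le8\sigma$, we apply \eqref{P} on the balls $B_{2^{-j}s}(x)$ and sum, to get
\[
\Big(\fint_{B_s(x)}|w-w(x)|^2\Big)^{1/2}\le C\sum_{j\ge0}2^{-j}s\,H(x,2^{-j}s)\le C\kappa\,(s/\sigma)^{1-\theta}.
\]
Comparing overlapping balls, we obtain $|w(x)-w(y)|\le C\kappa(d(x,y)/\sigma)^{1-\theta}$ on $E$. In particular $|w-1|\le C\kappa$ on $E$. Polarization gives the assertions on $G$ in (i) and (iv). It also gives
\begin{equation}\label{gram}
\fint_{B_s(x)}|G-\mathrm{Id}|\le C\kappa,\qquad\fint_{B_s(x)}(|\nabla u_j|-1)^2\le C\kappa^2,\qquad x\in E,\quad s\le8\sigma.
\end{equation}
The same summation applied to $u$ now yields
\begin{equation}\label{osc}
\fint_{B_s(x)}|u-u(x)|^2\le Cs^2,\qquad x\in E,\quad s\le8\sigma.
\end{equation}
Hence $u$ is $C$-Lipschitz on $E$. This proves (i) and (iv).

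To prove (ii), let $\chi$ be a $\sigma^{-1}$-Lipschitz cut-off, equal to $1$ on $B_\sigma(z)$ and to $0$ outside $B_{2\sigma}(z)$. Let $\eta\ge0$ be a fixed smooth function of a matrix, with $\eta(G)=1$ for $|G-\mathrm{Id}|\le1/4$ and $\eta(G)=0$ for $|G-\mathrm{Id}|\ge1/2$. The vector fields
\[
Y_j=\chi\,\eta(G)\sum_l(G^{-1})_{jl}\nabla u_l
\]
satisfy $|\diver Y_j|\le C(\sigma^{-1}+h_\rho[u])$ and vanish outside $B_{2\sigma}(z)$. For $\zeta\in C_c^\infty(\R^m)$ we have $Y_j(\zeta\circ u)=\chi\eta(G)\,(\partial_j\zeta)\circ u$. Thus the finite measure $\lambda=u_\#(\chi\eta(G)\mu)$ satisfies
\[
\Big|\int\partial_j\zeta\,d\lambda\Big|\le C\sigma^{-1}V(z,\sigma)\|\zeta\|_\infty.
\]
So $\lambda$ has a density in $BV(\R^m)$. The embedding $BV(\R^m)\subset L^{m/(m-1)}$, with $L^\infty$ for $m=1$, gives (ii).

We turn to (iii). Put $r=d(x,y)/L\le\sigma$, $t=r^2$, $V=V(x,r)$ and $B=B_{2Lr}(x)$. By the definition of $E$,
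\begin{equation}\label{small}
rH(x,s)\le K\kappa\qquad\text{for all }s\ge r.
\end{equation}
Summing over annuli with \eqref{vol}, we get $r^2\int h_r[u]^2\Phi_t(x,\cdot)\le C\kappa^2$. By \eqref{estZ} and \eqref{osc} there is $x'\in B_r(x)$ such that
\begin{equation}\label{pole}
\sum_j\int|Z_t[u_j](x',\cdot)|\le C\kappa r,\qquad|u(x')-u(x)|\le Cr.
\end{equation}
Define
\[
f=Vk_t(x',\cdot),\qquad\phi=\frac{u-u(x')}r,\qquad F=\frac{e^{-|\phi|^2/4}}f.
\]

We first show that $F$ is far from constant. On $B_r(x)$ we have $f\ge c$, so $F\le C_0$. By \eqref{osc}, \eqref{pole} and the hypothesis $|u(x)-u(y)|\le r$, we have $|\phi|\le C$ on half of $B_r(y)$. On $B_r(y)$ we also have $f\le Ce^{-c(L-2)^2}$. None of these constants depends on $L$. So we can fix $L$ such that $F\ge C_0+1$ on half of $B_r(y)$. From now on constants may depend on this structural $L$. Both balls lie in $B$, and \eqref{P} gives
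\begin{equation}\label{nonconst}
\fint_Br^2|\nabla F|^2\ge c.
\end{equation}

On $B$ we have $c\le f\le C$ and $F+F|\phi|\le C$. Moreover
\begin{equation}\label{gradF}
r\nabla F=-F\Big(\frac{r\nabla f}f+\frac12\sum_l\phi_l\nabla u_l\Big).
\end{equation}
Lemma \ref{lem_grad} gives $\fint_B(r|\nabla f|)^4\le C$. Together with \eqref{gram}, this shows that $r|\nabla F|\le\psi_1+\psi_2$, where $\fint_B\psi_1^4\le C$ and $\fint_B\psi_2^2\le C\kappa^2$. Let $S=\{r|\nabla F|\ge c_1\}\cap B$. By \eqref{nonconst},
\[
c\le c_1^2+C\big(\mu(S)/\mu(B)\big)^{1/2}+C\kappa^2.
\]
Hence $\mu(S)\ge c\mu(B)$ for a structural $c_1>0$ and all small $\kappa$.

On the other hand, $\nabla F$ is almost orthogonal to the $\nabla u_j$. Indeed \eqref{gradF} gives
\[
r\langle\nabla F,\nabla u_j\rangle=-\frac F2\Big(\frac{V\,Z_t[u_j](x',\cdot)}{rf}+\sum_l(G_{jl}-\delta_{jl})\phi_l\Big),
\]
so that $\fint_Br|\langle\nabla F,\nabla u_j\rangle|\le C\kappa$ by \eqref{pole} and \eqref{gram}.

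Let $\tilde u=(u,rf)\in\mathcal T^{m+1}$. By \eqref{hessk} and \eqref{small}, $\fint_{B_s(x)}h_r[\tilde u]^p\le Cr^{-p}$ for $s\ge r$. Since $\mu(S)\ge c\mu(B)$, Chebyshev's inequality and \eqref{max} give a point $z'\in S$ at which
\[
r|\langle\nabla F,\nabla u_j\rangle|\le C\kappa,\qquad|G-\mathrm{Id}|\le C\kappa,\qquad r|\nabla f|\le C,\qquad\sup_{s>0}\fint_{B_s(z')}h_r[\tilde u]^p\le Cr^{-p}.
\]
For $\kappa$ small, the component of $r\nabla F(z')$ orthogonal to the $\nabla u_j(z')$ has length at least $c_1/2$. By \eqref{gradF}, the corresponding component of $r\nabla f(z')$ has length at least $c$. Thus the Gram matrix $\tilde G$ of $\tilde u$ at $z'$ has eigenvalues in $[c,C]$. The map $\tilde G^{-1/2}\tilde u$ shows that $z'$ is $(m+1,cr)$-regular. It remains to take $\kappa\le c/L$.
\end{proof}

\subsection{Rectifiability}
Let $(X,d,\mu,o)$ be a limit of manifolds $(M_i,\mu_i,o_i)$ as in Theorem \ref{th_main}. We realize the convergence in a common proper metric space. The space $X$ is a locally doubling length space, so Lebesgue's differentiation theorem holds on it. Its spheres are porous, and hence null.

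We call $z\in X$ \emph{$(m,\rho)$-regular} if it is a limit of $(m,\rho)$-regular points $z_i\in M_i$ along some subsequence. In this case let $u_i$ and $E_i$ be given by Proposition \ref{prop}. Along a further subsequence, $E_i$ converges in the Hausdorff sense to a compact set $E\subseteq\overline B_{\kappa\rho}(z)$. The maps $(u_i-u_i(z_i))|_{E_i}$ converge uniformly to a Lipschitz map $u:E\to\R^m$. The measures $\mu_i|_{E_i}$ converge to a measure $\mu'\le\mu$ carried by $E$, of mass at least $\frac34\mu(B_{\kappa\rho}(z))$. The bound in (ii) passes to the limit for open sets $N$, so $u_\#\mu'$ is absolutely continuous. Finally, (iii) gives:
\begin{equation}\label{alt}
\begin{gathered}
\text{if }x,y\in E\text{ and }|u(x)-u(y)|<d(x,y)/L,\\
\text{then }\overline B_{2d(x,y)}(x)\text{ contains an }(m+1,\kappa d(x,y)/2)\text{-regular point.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem_piece}
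Let $W\subseteq X$ be a Borel set of positive measure. Then there are $m\le n$, an $(m,\rho)$-regular point $z$, and an $m$-piece $A\subseteq W\cap B_{\kappa\rho}(z)$ of positive measure.
\end{lemma}

\begin{proof}
Let $m$ be the largest integer for which some $(m,\rho)$-regular point $z$ satisfies
\begin{equation}\label{half}
\mu(B_{\kappa\rho}(z)\setminus W)<\tfrac12\mu(B_{\kappa\rho}(z)).
\end{equation}
A density point of $W$ shows that $m=0$ is admissible, and $m\le n$. Take $E,u,\mu'$ as above. By \eqref{half}, $\mu'(W)>0$. So the set $W\cap E\cap B_{\kappa\rho}(z)\cap\{d\mu'/d\mu>0\}$ has positive measure. Given $\epsilon>0$, it contains a Borel set $A$ of positive measure and small diameter such that
\[
\mu(B_{3s}(x)\setminus W)\le\epsilon\,\mu(B_{3s}(x))\qquad\text{for }x\in A,\quad0<s\le\operatorname{diam}A.
\]
Suppose that $x,y\in A$ and $|u(x)-u(y)|<s/L$, where $s=d(x,y)$. Let $z'$ be the point given by \eqref{alt}. The ball $B_{\kappa^2s/2}(z')$ lies in $B_{3s}(x)$, and has measure at least $c\mu(B_{3s}(x))$. If $\epsilon<c/2$, it satisfies \eqref{half}, against the maximality of $m$. Hence $u$ is bi-Lipschitz on $A$. Since $\mu|_A\ll\mu'$, the set $A$ is an $m$-piece.
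\end{proof}

By exhaustion, $X$ is a countable union of pieces of dimensions at most $n$, up to a null set. At almost every point $x$ of an $m$-piece $A$, the set $A$ has density one, and $u_\#(\mu|_A)$ has a finite positive density at $u(x)$. At such a point $V(x,r)$ is comparable to $r^m$ as $r\to0$. Thus
\begin{equation}\label{dim}
m(x)=\lim_{r\to0}\frac{\log V(x,r)}{\log r}\in\{0,\dots,n\}
\end{equation}
exists almost everywhere, and on each piece it equals the dimension of the piece almost everywhere.

\subsection{Constancy of the dimension}
We go back to one of the manifolds, with $V(o,1)=1$. Fix $\tau_0\in(0,1)$ and $x_0\in M$. Let $u=k_\tau(x_0,\cdot)$, with $\tau_0\le\tau\le1$, and let $0<t\le1/2$. We write $C'$ for constants which may also depend on $\tau_0$ and on an upper bound for $d(o,x_0)$. By \eqref{D}, \eqref{vol} and \eqref{gauss},
\begin{equation}\label{dom}
|\ell_t|\le C\big(1+d(o,\cdot)\big)\log(1/t).
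\end{equation}
For $R\ge1$ let $\chi=\min\{1,(2-d(x_0,\cdot)/R)_+\}$. Then
\[
\int\ell_t\,\Delta u=-\int\chi\langle\nabla u,\nabla\ell_t\rangle+\int\ell_t\big((1-\chi)\Delta u-\langle\nabla\chi,\nabla u\rangle\big).
\]
By \eqref{estl} and \eqref{hessk}, the first term is bounded by a constant $C'(R)$ which does not depend on $t$. In the second term, $1-\chi\le d(x_0,\cdot)/R$ and $|\nabla\chi|\le1/R$. So \eqref{gauss}, Lemma \ref{lem_grad} and \eqref{dom} bound it by $C'R^{-1}\log(1/t)$. Since $\Delta u=\partial_\tau k_\tau(x_0,\cdot)$, integration in $\tau$ gives
\begin{equation}\label{last}
\Big|\int\big(k_1(x_0,\cdot)-k_{\tau_0}(x_0,\cdot)\big)\,\ell_t\Big|\le C'(R)+\frac{C'}R\log\frac1t.
\end{equation}

The heat kernels of the $M_i$ are locally equi-H\"older. Along a subsequence, and for all rational $t\le1$, they converge locally uniformly to continuous kernels $k_t$ on $X$. These kernels have two-sided Gaussian bounds and total mass one, and they satisfy \eqref{dom} and \eqref{last}. By \eqref{dim}, $\ell_t/\log(1/t)\to m(\cdot)/2$ almost everywhere as $t\to0$. We divide \eqref{last} by $\log(1/t)$, let $t\to0$ by dominated convergence, and then let $R\to\infty$. The result is
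\[
\int_Xk_{\tau_0}(x_0,x)\,m(x)\,d\mu(x)=\int_Xk_1(x_0,x)\,m(x)\,d\mu(x),\qquad x_0\in X.
\]
As $\tau_0\to0$, the left-hand side tends to $m(x_0)$ at every Lebesgue point. The right-hand side is continuous in $x_0$. So $m(\cdot)$ agrees almost everywhere with a continuous function. This function takes integer values on a dense subset of the connected space $X$, and hence it is constant. This concludes the proof of Theorem \ref{th_main}.\qed

\section{Proof of Theorem \ref{th_large}}

We start with (a). Here we may use \eqref{vol} and \eqref{semi}, but not \eqref{gauss}. For $r\le1$ define
\[
\capa(x,r)=\inf\Big\{\int\big(|w|^p+r^p|\nabla w|^p\big):\ w\in\mathrm{Lip}_c(M),\ w(x)=1\Big\},\qquad\mathcal A(x,r)=\frac{V(x,r)}{\capa(x,r)}.
\]
By completeness, every locally Lipschitz $w\in W^{1,p}(M)$ satisfies
\begin{equation}\label{cap}
|w(x)|^p\capa(x,r)\le\int\big(|w|^p+r^p|\nabla w|^p\big).
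\end{equation}
We claim that $\mathcal A\le C$. Since $p>n$, the Euclidean Morrey inequality shows that $\mathcal A$ is bounded on $K\times(0,1]$ for each compact $K$. As $\capa$ increases with the radius, we have $\mathcal A(y,s/2)\ge\mathcal A(y,s)/C_1$, with $C_1=2^\nu C_D$.

Start from any pair $(x_0,r_0)$. If there are $y\in B_{2r_j}(x_j)$ and $s\le r_j$ with $\mathcal A(y,s)>2C_1\mathcal A(x_j,r_j)$, put $(x_{j+1},r_{j+1})=(y,s/2)$. At each step $\mathcal A$ at least doubles, and the points stay in $B_{4r_0}(x_0)$. So the process stops at a pair $(x,r)$ with $\mathcal A(x,r)\ge\mathcal A(x_0,r_0)$. Put $\beta=\capa(x,r)$. The stopping condition and \eqref{D} give
\begin{equation}\label{picked}
\capa(y,s)\ge c(s/r)^\nu\beta\qquad\text{for }y\in B_{2r}(x),\quad s\le r.
\end{equation}

By truncating an almost minimizer and multiplying by a cut-off, we find a Lipschitz function $w$, supported in $B_r(x)$, with $0\le w\le1$, $w(x)=1$ and $\int(w^p+r^p|\nabla w|^p)\le C\beta$. Testing $\capa(x,s)$ with $(2w-1)_+$, we get
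\[
c(s/r)^\nu\beta\le\mu\{w>1/2\}+C(s/r)^p\beta.
\]
Since $p>\nu$, a small structural value of $s/r$ gives $\mu\{w>1/2\}\ge c\beta$. Let $v=(w-1/4)_+$. Then $\mu\{v>0\}\le C\beta$, and with H\"older's inequality we obtain
\[
\|v\|_2^2\ge c\beta,\qquad\|v\|_1+\|v\|_p^p+r^2\|\nabla v\|_2^2\le C\beta.
\]
Let $u=P_{r^2}v$. The spectral theorem and Jensen's inequality give
\[
\int uv\ge\|v\|_2^2\exp\big(-r^2\|\nabla v\|_2^2/\|v\|_2^2\big)\ge c\beta.
\]
So $u(y_0)\ge c$ at some $y_0\in B_r(x)$. Now apply \eqref{cap} to $|\nabla u|$. By \eqref{picked} and \eqref{semi}, for $y\in B_{2r}(x)$,
\[
c\beta\,|\nabla u(y)|^p\le\|\nabla u\|_p^p+r^p\|\Hess u\|_p^p\le Cr^{-p}\beta.
\]
The unknown quantity $\beta$ cancels, and $|\nabla u|\le C/r$ on $B_{2r}(x)$. As in \cite[Proposition 2.1]{CS}, the gradient bound forces $u$ to spread out. Namely $u\ge c$ on $B_{cr}(y_0)$, so that $cV(x,r)\le\|u\|_p^p\le C\beta$. This proves the claim.

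From the claim, \eqref{cap} and \eqref{semi}, we get
\begin{equation}\label{sup}
|P_tf(x)|+\sqrt t\,|\nabla P_tf(x)|\le CV(x,\sqrt t)^{-1/p}\|f\|_p,\qquad x\in M,\quad t\le1.
\end{equation}
Let $\Omega\subseteq B_r(x)$ be open, with $r\le1$, and let $\lambda$ be its first Dirichlet eigenvalue. For $s\le r$, Jensen's inequality, Schur's test and \eqref{sup} give
\[
e^{-\lambda s^2}\le\|1_\Omega P_{s^2}1_\Omega\|_{2\to2}\le\sup_\Omega P_{s^2}1_\Omega\le C\Big(\frac{(r/s)^\nu\mu(\Omega)}{V(x,r)}\Big)^{1/p}.
\]
With $s=\min\{r,\lambda^{-1/2}\}$ this becomes the Faber-Krahn inequality
\[
1+r^2\lambda\ge c\big(V(x,r)/\mu(\Omega)\big)^{2/\nu}.
\]
It implies a scale invariant Sobolev inequality on balls of radius at most $1$, \cite{BCLS}, and hence the upper bound $k_t\le\Phi_t$ for $t\le1$, \cite[Section 5.2]{SC}.

By stochastic completeness, half of the mass of $k_{t/2}(y,\cdot)$ then lies in $B_{C\sqrt t}(y)$. Hence $k_t(y,y)=\|k_{t/2}(y,\cdot)\|_2^2\ge c/V(y,\sqrt t)$. Applying \eqref{sup} to $k_{t/2}(\cdot,y)$, we get $|\nabla_xk_t(x,y)|\le Ct^{-1/2}V(y,\sqrt t)^{-1}$ for $d(x,y)\le\sqrt t$. Therefore
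\[
k_t(x,y)\ge c/V(y,\sqrt t)\qquad\text{for }d(x,y)\le c\sqrt t.
\]
Chaining along geodesics gives the Gaussian lower bound. The two-sided bounds imply \eqref{P}, by the equivalence recalled before \eqref{gauss}. This proves (a).

\medskip

We turn to (b). By (a) and Theorem \ref{th_main}, $X$ is $m$-rectifiable for some $m\le n$. Let $m'$ be the largest integer for which $X$ has an $(m',\rho)$-regular point, for some $\rho$. Let $z$ be any such point, put $\sigma=\kappa\rho$, and take the limit map $u$ constructed before Lemma \ref{lem_piece}. By Proposition \ref{prop}(iv), $E=\overline B_\sigma(z)$ and $\mu'=\mu|_E$. By \eqref{alt} and the maximality of $m'$, the map $u$ is bi-Lipschitz on $E$. Thus $B_\sigma(z)$ is an $m'$-piece, and $m'=m$. If $m=0$ then $X$ is a point, so we assume $m\ge1$.

Along a subsequence, the Gram matrices converge uniformly to a positive definite matrix function $G$ of class $C^{0,1-\nu/p}$. Fix $x\in B_\sigma(z)$ and $\epsilon>0$. Let $T=G(x)^{-1/2}$ and $x_i\to x$. For large $i$, the $m$ singular values of $d(Tu_i)$ lie in $[(1+\epsilon)^{-1},1+\epsilon]$ on a ball about $x_i$ whose radius does not depend on $i$. So $Tu_i$ is $(1+\epsilon)$-Lipschitz on a smaller ball. Moreover short segments of $\R^m$ lift horizontally from the points of that ball, to curves which are at most $1+\epsilon$ times longer.

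Passing to the limit, we see that $u$ is open at $x$. Since $u$ is injective, we also see that $Tu$ is $(1+\epsilon)$-bi-Lipschitz near $x$. Hence $u$ maps $B_\sigma(z)$ onto an open set of $\R^m$, and it preserves the length of curves if this set is given the Riemannian metric $G^{-1}\circ u^{-1}$. As $X$ is a length space, $u$ is a local isometry.

Let $U$ be the union of the balls $B_{\kappa\rho}(z)$ over all $\rho$ and all $(m,\rho)$-regular points $z$. If $X\setminus U$ had positive measure, Lemma \ref{lem_piece} would give a piece of positive measure in it. This piece has dimension $m$, so by the same lemma it lies in one of the balls which form $U$. This contradiction proves (b).\qed

\begin{remark}\label{rmk}{\rm
Some restriction on $p$ is needed in (a). Let $M$ be the connected sum of two copies of $\R^n$, with $n\ge5$, flat outside a compact set $K$. Bochner's formula gives $\|\Hess u\|_2^2\le\|\Delta u\|_2^2+C\int_K|\nabla u|^2$. The last term is at most $C\|\Delta u\|_2^2$, by interior estimates and the Sobolev inequality $\|u\|_{2n/(n-4)}\le C\|\Delta u\|_2$. Thus all the rescalings of $M$ satisfy $(\mathrm D_n)$ and $(\mathrm{CZ}_2)$ with the same constants. Their Poincar\'e constants are unbounded, as one sees from a function equal to $1$ on one end and to $-1$ on the other.
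}\end{remark}

\section{Proof of Theorem \ref{th_UR}}

The volume bounds imply \eqref{D} with $\nu=n$. If $p>n$, then \eqref{P} follows from Theorem \ref{th_large}.

Let $z_0$ be the centre of the given ball and $\rho_0=R$. The point $z_0$ is $(0,\rho_0)$-regular. Suppose that $z_m$ is $(m,\rho_m)$-regular, with $m<n$, and take $\sigma,E,u$ from Proposition \ref{prop}. Since $\vol E\ge c\sigma^n$, for each $\epsilon\in(0,1)$ the set $E$ contains at least $c\epsilon^{-n}$ points at mutual distance at least $\epsilon\sigma$. Their images lie in a ball of radius $C\sigma$ of $\R^m$. This ball contains at most $C\epsilon^{-m}$ points at mutual distance greater than $\epsilon\sigma/L$.

For a small structural $\epsilon$, two of the points therefore satisfy $|u(x)-u(y)|\le\epsilon\sigma/L\le d(x,y)/L$. By Proposition \ref{prop}(iii) there is an $(m+1,\rho_{m+1})$-regular point $z_{m+1}$, with
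\[
\rho_{m+1}=\epsilon\kappa^2\rho_m,\qquad d(z_{m+1},z_m)\le5\kappa\rho_m.
\]
After $n$ steps we have an $(n,\rho_n)$-regular point $z_n$, with $\rho_n\ge cR$ and $\overline B_{\kappa\rho_n}(z_n)\subset B_R(z_0)$. Apply Proposition \ref{prop} once more. There are no $(n+1,\rho)$-regular points, so (i) and (iii) show that $u:E\to\R^n$ is $C$-bi-Lipschitz. Moreover $\vol E\ge cR^n$, and by (iv) the set $E$ is a closed ball if $p>n$.\qed

\section{An example of $W^{2,p}(M)\subsetneq H^{2,p}(M)$ in a whole quasi-isometry class}\label{sec_ex}

We prove Corollary \ref{cor}. On $\R^n$, with coordinates $(x,y,z,w)\in\R^3\times\R^{n-3}$, consider the metrics
\[
g^a=dx^2+dy^2+a^2(dz-x\,dy)^2+|dw|^2,\qquad a\ge1.
\]
They are left invariant on the product of the Heisenberg group with $\R^{n-3}$. The dilation $(x,y,z,w)\mapsto(ax,ay,a^2z,aw)$ pulls $g^1$ back to $a^2g^a$. The metric $g^1$ satisfies the doubling and Poincar\'e inequalities at all scales. Its balls have volume comparable to $r^n$ for $r\le1$, and to $r^{n+1}$ for $r\ge1$; see \cite[Section 5.6]{SC}. By scaling, the metrics $g^a$ satisfy $(\mathrm D_{n+1})$ and \eqref{P} uniformly. Moreover, for them $V(\cdot,r)/V(\cdot,1)$ is comparable to $r^{n+1}$ when $1/a\le r\le1$.

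Define
\[
g_0=dx^2+dy^2+\cosh^2x\,(dz-x\,dy)^2+|dw|^2.
\]
This metric is complete, since $g_0\ge g^1$. Let $g$ be quasi-isometric to $g_0$. The function $x$ is Lipschitz for $g$. So on a ball of bounded radius, $g$ is uniformly comparable to $g^a$, where $a$ is the value of $\cosh x$ at the centre. Hence $g$ satisfies $(\mathrm D_{n+1})$ and \eqref{P}.

Suppose that $W^{2,p}(\R^n,g)=H^{2,p}(\R^n,g)$ for some $p\ge2$. By the closed graph theorem, $g$ satisfies \eqref{CZ}. Let $(X,d,\mu,o)$ be a limit of $(\R^n,g,o_i)$, where $o_i=(i,0,0,0)$. Since $\cosh i\to\infty$, the measure $\mu(B_r(q))$ is comparable to $r^{n+1}$ for all $q\in B_1(o)$ and all $r\le1$. The limit in \eqref{dim} is then $n+1$ on $B_1(o)$, which contradicts Theorem \ref{th_main}.\qed

\begin{thebibliography}{99}

\bibitem{AT} L. Ambrosio and D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE \textbf{7} (2014).

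\bibitem{BCLS} D. Bakry, T. Coulhon, M. Ledoux and L. Saloff-Coste, \emph{Sobolev inequalities in disguise}, Indiana Univ. Math. J. \textbf{44} (1995).

\bibitem{BHS} D. Bate, M. Hyde and R. Schul, \emph{Uniformly rectifiable metric spaces: Lipschitz images, bi-lateral weak geometric lemma and corona decompositions}, arXiv:2306.12933.

\bibitem{BCF} F. Bernicot, T. Coulhon and D. Frey, \emph{Gaussian heat kernel bounds through elliptic Moser iteration}, arXiv:1407.3906.

\bibitem{BPS} E. Bru\`e, E. Pasqualetto and D. Semola, \emph{Rectifiability of $\mathrm{RCD}(K,N)$ spaces via $\delta$-splitting maps}, arXiv:2001.07911.

\bibitem{BS} E. Bru\`e and D. Semola, \emph{Constancy of the dimension for $\mathrm{RCD}(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem{CCT} J. Cao, L.-J. Cheng and A. Thalmaier, \emph{Hessian heat kernel estimates and Calder\'on-Zygmund inequalities on complete Riemannian manifolds}, preprint (2021).

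\bibitem{CMT1} G. Carron, I. Mondello and D. Tewodrose, \emph{Limits of manifolds with a Kato bound on the Ricci curvature. II}, arXiv:2205.01956.

\bibitem{CMT2} G. Carron, I. Mondello and D. Tewodrose, \emph{Kato meets Bakry-\'Emery}, arXiv:2305.07428.

\bibitem{CC} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. \textbf{54} (2000).

\bibitem{CN} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. \textbf{176} (2012).

\bibitem{CS} T. Coulhon and A. Sikora, \emph{Riesz meets Sobolev}, arXiv:0911.2313.

\bibitem{DN} G. De Philippis and J. N\'u\~nez-Zimbr\'on, \emph{The behavior of harmonic functions at singular points of $\mathrm{RCD}$ spaces}, Manuscripta Math. \textbf{171} (2023).

\bibitem{GP} B. G\"uneysu and S. Pigola, \emph{The Calder\'on-Zygmund inequality and Sobolev spaces on noncompact Riemannian manifolds}, Adv. Math. \textbf{281} (2015).

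\bibitem{GP2} B. G\"uneysu and S. Pigola, \emph{$L^p$-interpolation inequalities and global Sobolev regularity results}, with an appendix by O. Milatovic, Ann. Mat. Pura Appl. \textbf{198} (2019).

\bibitem{HW} Y. Han and B. Wang, \emph{The covariant Riesz transforms on Riemannian manifolds}, arXiv:2603.22963.

\bibitem{HS} W. Hebisch and L. Saloff-Coste, \emph{On the relation between elliptic and parabolic Harnack inequalities}, Ann. Inst. Fourier \textbf{51} (2001).

\bibitem{HMRV} S. Honda, L. Mari, M. Rimoldi and G. Veronelli, \emph{Density and non-density of $C_c^\infty\hookrightarrow W^{k,p}$ on complete manifolds with curvature bounds}, arXiv:2011.14630.

\bibitem{HVV} M. Hyde, M. Villa and I. Y. Violo, \emph{Ricci curvature bounded below and uniform rectifiability}, arXiv:2311.09907.

\bibitem{MMPV} L. Marini, S. Meda, S. Pigola and G. Veronelli, \emph{$L^p$ gradient estimates and Calder\'on-Zygmund inequalities under Ricci lower bounds}, arXiv:2207.08545.

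\bibitem{MN} A. Mondino and A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, London Math. Soc. Lecture Note Ser., vol. 289, Cambridge University Press, 2002.

\bibitem{Stein} E. M. Stein, \emph{Topics in harmonic analysis related to the Littlewood-Paley theory}, Ann. of Math. Stud., vol. 63, Princeton University Press, 1970.

\bibitem{V} G. Veronelli, \emph{Sobolev functions without compactly supported approximations}, Anal. PDE \textbf{15} (2022).

\end{thebibliography}

\end{document}
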